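\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\trop}{trop}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Lagrangian combs]{Lagrangian combs and the realizability of tropical curves}
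\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lagrangian lift of a smooth tropical curve in $\R^n$ is unobstructed, in the sense of Floer theory, if and only if the curve is the tropicalization of an algebraic curve over the Novikov field. This was conjectured by Hicks. More precisely, the algebraic curves with a given smooth tropicalization are exactly the curves which occur as Floer theoretic supports of branes on its lift. The main tool is an immersed Lagrangian, which we call a Lagrangian comb. It is obtained by attaching cylinders to the lift, and it is always unobstructed. As an example we give a numerical criterion for unobstructedness in genus one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of main results.}
A smooth tropical curve $\Xi$ in $\R^n$ can be lifted in two ways. On the algebraic side one looks for a curve in an algebraic torus whose tropicalization is $\Xi$. Such a curve is called a realization of $\Xi$. When $n\ge3$ it need not exist \cite[Example 5.12]{mikh_amoebas}, and its existence depends in a delicate way on the lengths of the edges \cite{speyer}. On the symplectic side one looks for a Lagrangian submanifold $\cL$ of $(\C^*)^n$ which projects to a small neighborhood of $\Xi$. Matessi \cite{matessi} and Mikhalkin \cite{mikh_lag} showed that this always exists: it is built out of Lagrangian pairs of pants and cylinders.

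Mirror symmetry predicts that the two lifts correspond to each other, so the algebraic obstruction must reappear in the Floer theory of $\cL$. Recall that $\cL$ is \emph{unobstructed} if it carries a rank one local system and a bounding cochain. We call such a structure a \emph{brane}. Hicks \cite[\S1.1]{hicks_real} conjectured that the lift of a tropical curve is unobstructed if and only if the curve is realizable. We prove this for smooth curves, in every genus and in every ambient dimension.

\begin{thm}\label{main_thm}
Let $\Xi$ be a smooth tropical curve in $\R^n$, with $n\ge3$, and let $\cL$ be a Lagrangian lift of $\Xi$. Then $\cL$ is unobstructed if and only if $\Xi$ is realizable over the Novikov field. More precisely:
\begin{itemize}
\item[a)] the support of every brane on $\cL$ is the union of a realization of $\Xi$ and a finite set;
\item[b)] every realization of $\Xi$ arises in this way from some brane on $\cL$.
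\end{itemize}
\end{thm}

Lifts are defined in \S\ref{lifts}. They include the lifts of Matessi and Mikhalkin, once these are sufficiently close to $\Xi$, and their twisted versions \cite[\S5.1, \S5.3]{matessi}. A realization is required to have multiplicity one on every edge. When $n=2$ the equivalence is trivial, since every plane tropical curve is realizable and $H^2(\cL)=0$. We use the Floer theory of Fukaya, Oh, Ohta and Ono \cite{fooo}, \cite{fooo_kur}, \cite{fukaya_corr}. The properties that we quote from it are listed in \S\ref{floer}.

\subsection{The support of a brane}
A point $z$ of the algebraic torus over the Novikov field determines a fibre of the map $\operatorname{Log}:(\C^*)^n\to\R^n$ together with a local system on it. The support of a brane is the set of those $z$ whose fibre has non-zero Floer cohomology with the brane. We show that this set is analytic, and that over each edge of $\Xi$ it is the graph of a function on an annulus. Part a) follows from these two facts. No computation is needed at the vertices.

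\subsection{Lagrangian combs}
The main difficulty is part b). The obstruction of $\cL$ is a sum over all holomorphic discs with boundary on $\cL$, and we do not compute it. Instead we enlarge $\Xi$ by adding $n-1$ straight lines, the \emph{teeth}, across each bounded edge. The \emph{Lagrangian comb} is the union of $\cL$ with the cylinders which lift the teeth. Deforming it along the intersections cancels every obstruction coming from the cycles of $\Xi$. The idea is borrowed from algebraic geometry, where one attaches rational curves to a curve in order to kill the first cohomology of its normal bundle \cite{kmm}, \cite{ghs}.

\subsection{Sketch of the proof of Theorem \ref{main_thm}}
Let $C$ be a realization of $\Xi$. The comb has so many bounding cochains that we can impose $n$ incidence conditions on its support near each vertex of $\Xi$. We choose conditions which are satisfied by $C$. A maximum principle on $\Xi$ then forces the support to contain $C$. Its remaining components are therefore translates of one dimensional subtori, one for each tooth. This is only possible if the bounding cochain is triangular with respect to the decomposition of the comb into $\cL$ and the cylinders. Its component on $\cL$ is then a bounding cochain for $\cL$ alone.

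\subsection{Mirror symmetry}
In \cite[\S1.6]{matessi} Matessi proposed that the Lagrangian lifts of a tropical variety should be mirror to coherent sheaves supported on its complex lifts. Theorem \ref{main_thm} confirms this for smooth curves at the level of supports. We do not construct the sheaves themselves.

The closest earlier results are due to Hicks. He proved that lifts of hypersurfaces are unobstructed \cite{hicks_hyp}, and that the same holds for smooth curves of genus zero \cite{hicks_real}. In the latter paper he also showed that the support of a brane projects onto the tropical variety. He deduced that unobstructedness implies realizability, assuming that the family Floer functor \cite{abouzaid} extends to this setting. Our Proposition \ref{edge} refines his argument, and Proposition \ref{analytic}, an application of a trick of Fukaya \cite{fukaya_cyc}, replaces his assumption. Holomorphic discs with boundary on tropical Lagrangians are studied by Woodward \cite{woodward}. Lifts of tropical curves have also been constructed in mirror quintics \cite{mak_ruddat} and as special Lagrangians \cite{cll}.

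\subsection{Structure of the paper}
In Section \ref{setup_sec} we define realizations, teeth and lifts, and we recall the Floer theory which we need. In Section \ref{support_sec} we study supports and prove part a). In Section \ref{comb_sec} we show that Lagrangian combs are unobstructed. Part b) is proved in Section \ref{proof_sec}, and Section \ref{examples_sec} contains examples. The Appendix proves the maximum principle.

\subsection{Notation.}
The Novikov field is
\[
\Lambda=\Big\{\sum_{k\ge0}c_kt^{E_k}\ \Big|\ c_k\in\C,\ E_k\in\R,\ E_k\to+\infty\Big\}.
\]
It is algebraically closed and complete for the valuation $\val$ given by the lowest exponent. We write $\Lambda_0$ for the valuation ring and $\Lambda_+$ for its maximal ideal. The symbol $o(t^E)$ stands for terms of valuation greater than $E$. Cohomology has complex coefficients.

\section{Tropical curves and their lifts}\label{setup_sec}

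\subsection{The set-up}
Let $M\cong\Z^n$ be a lattice with $n\ge3$, let $N$ be its dual and let $T=N_\R/N$. We consider
\[
X=M_\R\times T,\qquad \omega=d\inn{x}{d\theta},
\]
with the projection $f:X\to M_\R$ and its fibres $F_x$. Thus $H_1(F_x,\Z)=N$ and $H^1(F_x)=M_\C$. The mirror torus is $\TT=\Hom(N,\Lambda^*)$. We write $z^m$ for the value of $z\in\TT$ on $m\in N$, and $\val:\TT\to M_\R$ for the tropicalization map. If $\val z=x$, we denote by $F_z$ the fibre $F_x$ with the local system whose holonomy along $m$ is $t^{-\inn{x}{m}}z^m$. An element $\beta\in M\otimes\Lambda_+$ defines a point $e^\beta\in\TT$ of valuation zero.

\subsection{Realizations}\label{realizations}
A \emph{smooth tropical curve} $\Xi\subset M_\R$ is a finite, connected, embedded trivalent graph, whose edges are segments or rays of rational slope, with the following property. At each vertex the primitive outgoing directions satisfy $u_0+u_1+u_2=0$, and $u_1,u_2$ are part of a basis of $M$. We assume that $\Xi$ has at least one vertex.

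\begin{defi}
Let $\Gamma\subset M_\R$ be a graph with edges of rational slope. A \emph{realization} of $\Gamma$ is a reduced algebraic curve $Y\subset\TT$ whose tropicalization is $\Gamma$, with multiplicity one on every edge.
\end{defi}

A realization of $\Xi$ is irreducible, because $\Xi$ has no proper balanced subgraph.

Suppose that $z\in\TT$ lies over the interior of an edge with primitive direction $u$. The \emph{position} of $z$ is its restriction to $u^\perp\subset N$. The \emph{phase} of $z$ is the element of $\Hom(u^\perp,\C^*)$ obtained by reducing the holonomy of $F_z$ modulo $\Lambda_+$.

Choose $m\in N$ with $\inn um=1$. Over the interior of the edge, the function $\zeta=z^m$ maps a realization finitely and with degree one, hence isomorphically, onto an open annulus. The characters in $u^\perp$ become units of constant valuation on this annulus, so their Laurent series are dominated by the constant terms. In particular the phase of a realization is constant along each edge. On a ray these units extend across the puncture. If $\Gamma$ is a straight line, they extend to $\PP^1$, so all points of a realization of a line have the same position.

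\begin{lem}\label{initial}
Let $Y$ be a realization of a graph which agrees with $\Xi$ near a vertex $v$. Let $z_1,\dots,z_n$ be the coordinates dual to a basis of $M$ which starts with $u_1,u_2$. Then the initial degeneration $\ini_v(Y)$ is, as a scheme, a translate of the line
\begin{equation}\label{line}
1+z_1+z_2=0,\qquad z_3=\dots=z_n=1 .
\end{equation}
The translate is determined by the phases of $Y$ along the three edges at $v$.
\end{lem}

\begin{proof}
The cycle of $\ini_v(Y)$ tropicalizes to the star of $v$ with weights one. So it is an irreducible curve with multiplicity one on which $z_3,\dots,z_n$ are constant, and its Newton polygon is the unit triangle. It is therefore a translate of \eqref{line}. We must exclude embedded points. The canonical reduction of the affinoid $Y\cap\val^{-1}(v)$ is finite over this line, and it is birational to it because the multiplicity is one \cite[\S4]{bpr}. Since the line is normal, the two are isomorphic. Hence every power bounded function on the affinoid extends to a power bounded function on $\val^{-1}(v)$ \cite[\S6.4]{bgr}, and $\ini_v(Y)$ equals the canonical reduction. The last claim holds because $u_1^\perp+u_2^\perp=N$.
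\end{proof}

\subsection{Teeth}
\begin{lem}
For each bounded edge $e$ of $\Xi$, with primitive direction $u$, we can choose a basis $u,w_1,\dots,w_{n-1}$ of $M$ and distinct interior points $c_1,\dots,c_{n-1}$ of $e$ with the following property. Each line $c_i+\R w_i$ meets $\Xi$ only at $c_i$, and the lines chosen for all the edges are pairwise disjoint.
\end{lem}

\begin{proof}
Proceed one edge at a time, and call an obstacle any other edge or any line already chosen. Finitely many planes are spanned by $e$ and an obstacle coplanar with it. Since $n-1\ge2$, we can choose the basis so that no $w_i$ is parallel to any of them. An obstacle which is skew to $e$ meets the plane $e+\R w_i$ in at most one point, so it excludes at most one value of $c_i$. Two lines through different points of $e$ are skew.
\end{proof}

We fix such lines once and for all and call them the \emph{teeth}. We number all of them by one index, so that $\ell_i=c_i+\R w_i$, and we call the $c_i$ the \emph{crossings}. The \emph{comb} is $\Xi^+=\Xi\cup\bigcup_i\ell_i$. An \emph{arc} is a connected component of the complement in $\Xi^+$ of the vertices and the crossings. Notice that no arc is adjacent to two vertices of $\Xi$.

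We also fix closed balls $B_v$ centered at the vertices, small enough to be disjoint from each other, from the teeth and from the edges not containing $v$. A point of an arc is \emph{ordinary} if it lies outside the balls.

\subsection{Lagrangian lifts}\label{lifts}
\begin{defi}\label{lift_def}
A \emph{Lagrangian lift} of $\Xi$ is a properly embedded, graded, spin Lagrangian submanifold $\cL\subset X$ such that:
\begin{itemize}
\item[i)] $f(\cL)\subset\Xi\cup\bigcup_vB_v$;
\item[ii)] if $x$ is a point of an edge with direction $u$, not in the interior of a ball, then $T_x=\cL\cap F_x$ is a coset of the subtorus $u^\perp_\R/u^\perp$, which depends smoothly on $x$ and is eventually constant along each ray;
\item[iii)] for $\cL_v=\cL\cap f^{-1}(B_v)$, the restriction map $H^2(\cL_v)\to H^2(\partial\cL_v)$ is injective.
\end{itemize}
\end{defi}

In the constructions of \cite{matessi} and \cite{mikh_lag}, $\cL_v$ is the product of a pair of pants and a torus of dimension $n-2$, so iii) follows from the K\"unneth formula. These lifts can be made to lie over arbitrarily small balls, and they are graded and spin \cite[\S3]{hicks_real}. The twisted lifts of \cite[\S5.1]{matessi} are obtained by letting $T_x$ vary along the edges. This changes neither the manifold nor the Maslov class.

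Each tooth lifts to a Lagrangian cylinder $Z_i=\ell_i\times(w^\perp_{i,\R}/w_i^\perp)$. It meets $\cL$ cleanly in a torus $K_i$ of dimension $n-2$ lying over $c_i$. The \emph{Lagrangian comb} is the immersed Lagrangian
\[
\cL^+=\cL\cup\bigcup_iZ_i .
\]
Over an ordinary point $x$ of a tooth we also write $T_x=Z_i\cap F_x$. For an ordinary point of any arc, with direction $u$, we have $H^1(T_x)=M_\C/\C u$.

\subsection{Floer theory}\label{floer}
Consider finitely many Lagrangians $L_a$, each of which is $\cL$, a cylinder $Z_i$, or a torus Hamiltonian isotopic to a fibre. Suppose that they intersect cleanly and that no three of them meet. Give each one a grading, a spin structure and a rank one local system with holonomy in $\Lambda_0^*$.

These data define a curved filtered $A_\infty$ category \cite[\S3]{fukaya_corr}, \cite{fooo}, \cite{fooo_kur}. The space $CF(L_a,L_b)$ consists of differential forms on $L_a\cap L_b$ with coefficients in $\Lambda_0$. They are twisted by the two local systems and by a local system of signs, which is trivial when $a=b$, and their degree is shifted by a Maslov index. The operations
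\[
\m_k:CF(L_{a_0},L_{a_1})\otimes\dots\otimes CF(L_{a_{k-1}},L_{a_k})\to CF(L_{a_0},L_{a_k})
\]
count holomorphic polygons with weight $t^{\mathrm{area}}$, and the areas form a discrete set. We write $\bar\m_k$ for the reduction modulo $\Lambda_+$, which is the contribution of constant polygons. We use the following properties of this construction. All signs depend only on degrees.

\begin{itemize}
\item[(F1)] We have $\bar\m_0=0$, and $\bar\m_1$ is the de Rham differential $d$, up to sign. A constant polygon with a corner on a component $K$ of $L_a\cap L_b$, $a\ne b$, only involves a small neighborhood of $K$. The product of a form on $L_a$ or $L_b$ with a form on $K$ is given in cohomology by restriction and wedge product. The degree shifts of $K$ in $CF(L_a,L_b)$ and $CF(L_b,L_a)$ add up to $n-\dim K$. When $K$ is a torus, its two twisting local systems are dual. The product of these two spaces is supported near $K$, and in cohomology it is the wedge product followed by the Gysin map to the compactly supported cohomology of a tubular neighborhood of $K$ in $L_a$.
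\item[(F2)] The local systems enter through their parallel transport along the sides of the polygons, and through the twisting of $d$.
\end{itemize}

Let $\cK$ be $\cL$, $\cL^+$ or one cylinder $Z_i$, and let $CF(\cK)$ be the sum of the morphism spaces between its components. A \emph{brane} on $\cK$ consists of a local system $\rho$ on the components and an element $b\in CF^1(\cK)$, with coefficients in $\Lambda_+$, such that $\sum_k\m_k(b,\dots,b)=0$. A fibre bounds no disc of positive area, so its only operations with $k\le1$ are $\m_0=0$ and $\m_1=\pm d$. Hence
\[
\n_b(\varphi)=\sum_{k\ge0}\m_{k+1}(b,\dots,b,\varphi)
\]
is a differential on $CF(\cK,F_z)$.

\begin{itemize}
\item[(F3)] A path of tame almost complex structures and perturbation data identifies the branes at its two ends, up to gauge equivalence and without changing $\rho$. With this identification, the cohomology $HF(\cK,F_z)$ of $\n_b$ over $\Lambda$ is independent of these choices, and it is invariant under Hamiltonian isotopies of $F_z$. See \cite[Chapters 4, 5]{fooo} and \cite[\S\S14, 15]{fukaya_corr}.
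\end{itemize}
In particular $HF(\cK,F_z)$ is defined for all $z$, after perturbing the fibre.

The references treat compact Lagrangians. Compactness is needed there for the moduli spaces of non-constant polygons, and it holds for these in our setting too. We use almost complex structures which are standard outside a compact set. At infinity $\cK$ is a finite union of flat half cylinders at positive distance from each other. A disc with boundary on one of them has area zero, so every non-constant polygon meets a fixed compact set. By the monotonicity lemma \cite{sikorav}, the polygons of bounded area then stay in a compact set. Constant discs on a single component need no perturbation. We impose no condition at infinity on differential forms.

\section{The support of a brane}\label{support_sec}

In this section $(\Gamma,\cK)$ is one of the pairs $(\Xi,\cL)$, $(\Xi^+,\cL^+)$ or $(\ell_i,Z_i)$, and we fix a brane $(\rho,b)$ on $\cK$. Its \emph{support} is
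\[
\Supp=\{z\in\TT\mid HF(\cK,F_z)\ne0\}.
\]
Clearly $\val(\Supp)\subset f(\cK)$.

\subsection{The support is analytic}
The following argument is Fukaya's trick \cite{fukaya_cyc}. See also \cite{abouzaid}, \cite{tu}.

\begin{prop}\label{analytic}
The support is a closed analytic subset of $\TT$.
\end{prop}

\begin{proof}
Fix $x\in M_\R$. Let $F$ be a Hamiltonian perturbation of $F_x$ which is transverse to $\cK$ and avoids the tori $K_i$. Choose closed one forms $\eta_\xi$ on $F$, depending linearly on $\xi\in M_\R$, which have class $\xi$ and vanish near the finite set $F\cap\cK$. For $\xi$ in a small cube $Q$ around the origin, the graph of $\eta_\xi$ in a Weinstein neighborhood of $F$ is Hamiltonian isotopic to $F_{x+\xi}$.

There is a smooth family of compactly supported diffeomorphisms $\Phi_\xi$, with $\Phi_0=\mathrm{id}$, which map $F$ to these graphs and are the identity near $\cK$. If $Q$ is small, all the almost complex structures $(\Phi_\xi)_*J$ are tame. We use $\Phi_\xi$ to carry over the moduli spaces and the perturbation data. Along the path $(\Phi_{s\xi})_*J$, the moduli spaces, evaluation maps and areas which define $CF(\cK)$ do not change. So the identification in (F3) is the identity, and $b$ represents the same brane for every $\xi$.

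The polygons which define $\n_b$ do not change either. By Stokes' theorem, the area of a polygon increases by the integral of $\eta_\xi$ along its side on $F$. Join the points of $F\cap\cK$ to a base point of $F$, so that each such side defines a class in $N$. By (F2), after rescaling the generators, the complex computing $HF(\cK,F_z)$ for $\val z\in x+Q$ has matrix entries
\[
\sum_{m\in N}c_mz^m,
\]
where the $c_m\in\Lambda$ do not depend on $z$. These series converge at every such $z$, by Gromov compactness for $(\Phi_\xi)_*J$. They are therefore analytic functions on the affinoid $\val^{-1}(x+Q)$. We obtain a bounded complex of finite free modules over this affinoid, and the support is the set of points where its fibre is not exact. This set is defined by the vanishing of minors.
\end{proof}

\subsection{The support over an edge}
Let $x\in\Gamma$ be an ordinary point of an arc with direction $u$. Then $\cK$ meets $F_x$ cleanly in $T_x$, and we grade $F_x$ so that the functions on $T_x$ have degree zero in $CF(\cK,F_z)$. There is exactly one phase of $z$ for which the twisting local system on $T_x$ is trivial modulo $\Lambda_+$. We call it the \emph{phase of $\rho$} at $x$. It is the reduced holonomy of $\rho$ on $T_x$ times a sign character which does not depend on $\rho$. It is constant along each edge of $\Xi$, also across the crossings, and along each tooth.

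When $z$ has this phase, we denote by $1\in CF^0(\cK,F_z)$ a non-zero section which is parallel modulo $\Lambda_+$. Since there is nothing in negative degree,
\begin{equation}\label{cocycle}
\text{if some $1+\psi$ with $\val\psi>0$ is a cocycle, then $z\in\Supp$.}
\end{equation}
Choose $m\in N$ with $\inn um=1$, and identify $H^1(T_x)$ with the subspace $m^\perp\subset M_\C$. Replacing $z$ by $ze^\beta$, with $\beta=t^E\bar\beta+o(t^E)$ and $E>0$, changes the differential by
\begin{equation}\label{variation}
\pm\,t^E\,\bar\beta\wedge(\,\cdot\,)+o(t^E).
\end{equation}
Indeed by (F2) every operation changes by a multiple of $t^E$, and all terms of $\n_b$ other than $d$ already have positive valuation.

\begin{prop}\label{edge}
For every $\zeta\in\Lambda^*$ with $\val\zeta=\inn xm$ there is exactly one $z\in\Supp$ with $\val z=x$ and $z^m=\zeta$. Its phase is the phase of $\rho$.
\end{prop}

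\begin{proof}
If $z$ has a different phase, then modulo $\Lambda_+$ the Floer complex is the de Rham complex of a torus with coefficients in a non-trivial rank one local system. This is acyclic, so $z\notin\Supp$.

Start from any $z$ with the right phase and with $z^m=\zeta$. Suppose that $\n_b(1+\psi)=t^E\theta+o(t^E)$. Since $\n_b^2=0$, the one form $\theta$ is closed. By \eqref{variation} we can cancel it by adding a multiple of $t^E$ to $\psi$ and replacing $z$ by $ze^\beta$, with $\beta\in t^Em^\perp$. The exponents which occur lie in a discrete monoid, so this process converges. We get a point $z$ and a cocycle $\varphi=1+\psi$, and $z\in\Supp$ by \eqref{cocycle}.

For uniqueness we use the module structure over the fibre, as in \cite{hicks_real}. If $a$ is a closed form on $F_x$, the $A_\infty$ relations show that $\sum_k\m_{k+2}(b,\dots,b,\varphi,a)$ is a cocycle. Modulo $\Lambda_+$ its class is $\pm[a|_{T_x}]$. So every class in $H^*(T_x)$ lifts to a cocycle. By the homological perturbation lemma, $CF(\cK,F_z)$ is then homotopy equivalent over $\Lambda_0$ to $H^*(T_x)\otimes\Lambda_0$ with the zero differential.

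Any other candidate has the form $ze^\beta$ with $\beta=t^E\bar\beta+o(t^E)$ and $0\ne\bar\beta\in m^\perp$. By \eqref{variation} and the perturbation lemma again, its Floer complex is equivalent to $H^*(T_x)\otimes\Lambda_0$ with a differential $\pm t^E\bar\beta\wedge(\,\cdot\,)+o(t^E)$. Multiplication by $\bar\beta$ is exact on the exterior algebra $H^*(T_x)$. Hence this complex is acyclic over $\Lambda$.
\end{proof}

\subsection{The support is a realization}
The case $\Gamma=\Xi$ of the next statement is part a) of Theorem \ref{main_thm}.

\begin{prop}\label{curve}
The support is the union of a realization $Y$ of $\Gamma$ and a finite set. Over ordinary points it coincides with $Y$.
\end{prop}

\begin{proof}
Consider an open interval of ordinary points. By Propositions \ref{analytic} and \ref{edge}, the function $z^m$ maps the part of the support over this interval properly and bijectively onto an annulus. In characteristic zero such a map is an isomorphism, for the reduced structure. So this part of the support is a smooth curve which tropicalizes with multiplicity one.

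An irreducible component of the support which does not meet any of these parts has bounded valuation. It is then closed in a projective compactification of $\TT$, hence algebraic, hence a point. There are finitely many such points, since they lie over a compact set. Let $Y$ be the union of the other components.

Over the far part of each ray of $\Gamma$, the curve $Y$ is a graph over a punctured disc, and it extends across the puncture as in \S\ref{realizations}. So by adding finitely many points we obtain a closed analytic curve in a projective toric variety. By GAGA, $Y$ is algebraic.

Its tropicalization is a balanced weighted graph which agrees with $\Gamma$ outside the balls. Take its part inside $B_v$ and prolong the three ends to infinity. We obtain a tropical curve with ends $u_0,u_1,u_2$ of weight one. It is connected, since no proper subset of the ends is balanced. Linear functions which vanish on $u_1$ and $u_2$ are bounded on it, hence constant. So it is a plane tropical curve of degree one, and it is the star of $v$.
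\end{proof}

\section{Lagrangian combs}\label{comb_sec}

\subsection{The construction}
Fix a complex local system $\rho$ of rank one on $\c L$. Since $K_i$ is a subtorus of a fibre of $Z_i$, we can choose a complex local system on $Z_i$ such that the twisting system of $CF(Z_i,\cL)$ is trivial. We grade $Z_i$ so that the functions on $K_i$ have degree one in $CF(Z_i,\cL)$. Since $K_i$ has codimension two, both statements then hold also for $CF(\cL,Z_i)$. Write
\[
CF(\cL^+)=D\oplus P\oplus Q,
\]
where
\[
D=CF(\cL)\oplus\bigoplus_iCF(Z_i),\qquad P=\bigoplus_iCF(Z_i,\cL),\qquad Q=\bigoplus_iCF(\cL,Z_i).
\]
We denote the summands of $P$ and $Q$ by $P_i$ and $Q_i$. Let $p\in P$ be the element of degree one which is a non-zero parallel section on each $K_i$.

The cylinders are pairwise disjoint. So a composable string of morphisms can enter $Z_i$ only through $Q_i$, and leave it only through $P_i$. In particular there is an entry from $Q$ between any two entries from $P$. It follows that the equation
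\begin{equation}\label{mc}
\sum_k\m_k(p+b,\dots,p+b)=0
\end{equation}
makes sense for every $b\in CF^1(\cL^+)$ with coefficients in $\Lambda_+$, although $p$ has valuation zero. Multiplying $P$ by $t^\kappa$ and $Q$ by $t^{-\kappa}$ commutes with all the operations. For small $\kappa>0$ it turns a solution $p+b$ into a brane on $\cL^+$, without changing the differential of $CF(\cL^+,F_z)$ over ordinary points. We will therefore regard solutions of \eqref{mc} as branes.

Let $\cA$ be the reduction of $CF(\cL^+)$ modulo $\Lambda_+$. The element $p$ solves \eqref{mc} modulo $\Lambda_+$, and the linearization at $p$ is the differential
\[
\delta a=\bar\m_1(a)+\bar\m_2(p,a)+\bar\m_2(a,p)+\bar\m_3(p,a,p)
\]
on $\cA$. By (F1) it has the following form, up to signs.
\begin{itemize}
\item On $P$ it is $d$.
\item On $D$ it is $d$, plus a map to $P$ which restricts forms from $\cL$ and $Z_i$ to $K_i$.
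\item On $Q_i$ it is $d$, plus the Gysin maps $\gamma_i$ from $K_i$ to $\cL$ and to $Z_i$, plus a map to $P_i$.
\end{itemize}

\subsection{The cohomology of a comb}
Choose an ordinary point $x_\alpha$ on each arc $\alpha$ of $\Xi^+$, including the two halves of each tooth. Let $T_\alpha=T_{x_\alpha}$. Near $T_\alpha$ the differential $\delta$ is just $d$, so there are restriction maps
\[
r_\alpha:H^*(\cA)\to H^*(T_\alpha).
\]
By (F1) they are induced, up to sign, by the chain maps $\bar\m_2(\,\cdot\,,1)$, which we also denote by $r_\alpha$.

The torus $K_i$ is a hypersurface in the fibres over $c_i$ of both $\cL$ and $Z_i$. Let $u$ be the direction of the edge through $c_i$. Then the Poincar\'e dual of $K_i$ is $\pm w_i\in M_\C/\C u$ in the first fibre and $\pm u\in M_\C/\C w_i$ in the second. Stokes' theorem gives the following \emph{jump formula}. Let $y$ be a closed form on $K_i$, and let $a$ be a form on $Z_i$ with $da=\gamma_i(y)$. Then the classes of $a$ on the two ends of $Z_i$ differ by $\pm u\wedge[y]$. This vanishes only if $[y]=0$. Similarly, on $\cL$ the class jumps by $\pm w_i\wedge[y]$ across $c_i$.

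\begin{lem}\label{cohomology}\
\begin{itemize}
\item[a)] The map $(r_\alpha):H^2(\cA)\to\bigoplus_\alpha H^2(T_\alpha)$ is injective.
\item[b)] Choose any $s_v\in M_\C$ for each vertex $v$ of $\Xi$. Then there is a class $a\in H^1(\cA)$ such that $r_\alpha(a)=s_v \bmod u_\alpha$ whenever $\alpha$ is adjacent to $v$, where $u_\alpha$ is the direction of $\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
We first make two observations. The form $\gamma_i(1)$ is exact on $Z_i$, since $Z_i$ retracts onto a torus outside its support. Moreover every closed element of $P$ is $\delta$-exact, since $H^*(Z_i)\to H^*(K_i)$ is surjective.

a) Let $o$ be a cocycle of degree two with all $r_\alpha[o]=0$. Its component in $Q_i$ is a closed one form on $K_i$. By the jump formula on $Z_i$, this form is exact. After subtracting a coboundary, $o$ has no component in $Q$, and so its components on $\cL$ and on the $Z_i$ are closed.

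By condition iii) of Definition \ref{lift_def}, the component on $\cL$ is exact on each $\cL_v$. By the Mayer--Vietoris sequence its class is a sum of Gysin images of classes in $H^1(T_x)$, with one point $x$ on each bounded edge. The directions $w_i$ of the teeth on that edge form a basis of $H^1(T_x)$, and the Gysin image of $w_i$ is $\pm[\gamma_i(1)]$. So after subtracting $\delta$ of a constant element of $Q$, the component on $\cL$ is exact. The components on the $Z_i$ are exact too, since they are closed and their restrictions to the ends are exact. After subtracting another coboundary we have $o\in P$, and we conclude by the second observation.

b) Let $e$ be a bounded edge joining $v$ and $v'$. Modulo the direction of $e$, the difference $s_{v'}-s_v$ is a linear combination of the directions of the teeth on $e$. By the jump formula and the Mayer--Vietoris sequence, there are constants $y_i$ and a one form on $\cL$ whose differential is $\sum y_i\gamma_i(1)$ and whose class on each $\cL_v$ is the pull back of $s_v\in H^1(T)$. Add the constants $\pm y_i\in Q_i$ and, by the first observation, suitable one forms on the $Z_i$. The result has its coboundary in $P$. By the second observation we can correct it to a cocycle, by adding closed forms on the $Z_i$ and an element of $P$.
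\end{proof}

\subsection{Combs are unobstructed}
We solve \eqref{mc} together with incidence conditions on the support. For each arc $\alpha$ choose:
\begin{itemize}
\item a character $m_\alpha\in N$ with $\inn{u_\alpha}{m_\alpha}=1$;
\item a point $z_\alpha\in\TT$ over $x_\alpha$ which has the phase of the chosen local system;
\item a subspace $W_\alpha\subset m_\alpha^\perp\cong H^1(T_\alpha)$.
\end{itemize}
The unknowns are $b$, elements $\psi_\alpha$ of degree zero and elements $\beta_\alpha\in W_\alpha\otimes\Lambda_+$, all of positive valuation. The equations are \eqref{mc} and
\begin{equation}\label{incidence}
\n_{p+b}(1+\psi_\alpha)=0\quad\text{in}\quad CF(\cL^+,F_{z_\alpha e^{\beta_\alpha}}).
\end{equation}
By \eqref{cocycle}, they imply that $z_\alpha e^{\beta_\alpha}$ lies in the support of $p+b$.

\begin{prop}\label{hensel}
Suppose that the map
\begin{equation}\label{onto}
H^1(\cA)\oplus\bigoplus_\alpha W_\alpha\to\bigoplus_\alpha H^1(T_\alpha),
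\end{equation}
given by the $r_\alpha$ and the inclusions, is surjective. Then the system \eqref{mc}, \eqref{incidence} has a solution. More precisely, every solution modulo $t^E$ is congruent modulo $t^E$ to an exact solution. The same holds for a single cylinder $Z_i$ with its two arcs, taking $p=0$ and $W_\alpha=m_\alpha^\perp$.
\end{prop}

\begin{proof}
The zero values of the unknowns give a solution modulo $\Lambda_+$. Suppose that we have a solution modulo $t^E$, with $E>0$. Let $o$ and $\theta_\alpha$ be the coefficients of $t^E$ in the left hand sides of \eqref{mc} and \eqref{incidence}. The $A_\infty$ relations give
\[
\delta o=0,\qquad d\theta_\alpha=\pm r_\alpha(o).
\]
Add $t^Ea$, $t^E\bar\psi_\alpha$ and $t^E\bar\beta_\alpha$ to the unknowns. By \eqref{variation}, this changes $o$ and $\theta_\alpha$ by
\begin{equation}\label{linear}
\delta a\qquad\text{and}\qquad \pm d\bar\psi_\alpha\pm r_\alpha(a)\pm\bar\beta_\alpha .
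\end{equation}
No other terms appear, because a constant polygon cannot have corners on both $K_i$ and $T_\alpha$.

Since $r_\alpha(o)$ is exact for all $\alpha$, part a) of Lemma \ref{cohomology} shows that $o$ is $\delta$-exact. After a first correction we have $o=0$, and then the $\theta_\alpha$ are closed. By the surjectivity of \eqref{onto} we can cancel them by a second correction with $\delta a=0$. The exponents which occur lie in a discrete monoid, generated by the areas and by the exponents in the initial data. So the process converges.

For a single cylinder, $\cA$ is the de Rham complex of $Z_i$. The maps $r_\alpha$ are isomorphisms and the same proof applies.
\end{proof}

Taking $W_\alpha=m_\alpha^\perp$ for all $\alpha$, we obtain the following.

\begin{cor}\label{comb_unobstructed}
For every complex local system $\rho$ on $\cL$, equation \eqref{mc} has a solution. In particular the Lagrangian comb is unobstructed.
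\end{cor}

\section{From realizations to branes}\label{proof_sec}

In this section we prove part b) of Theorem \ref{main_thm}. We first describe the incidence conditions which we will use.

\subsection{Incidence conditions}
For an arc $\alpha$ contained in a bounded edge of $\Xi$, we take $m_\alpha$ to be the first element of the basis dual to $u,w_1,\dots,w_{n-1}$, and we put $u_\alpha=u$. For the other arcs the choice is arbitrary. At each vertex $v$ choose two of the three adjacent arcs, $\alpha_1(v)$ and $\alpha_2(v)$, with directions $u_1$ and $u_2$. Choose also $n_v\in N$ with $\inn{u_1}{n_v}=1$ and $\inn{u_2}{n_v}=0$. Define
\begin{equation}\label{spaces}
W_{\alpha_1(v)}=0,\qquad W_{\alpha_2(v)}=m_{\alpha_2(v)}^\perp\cap n_v^\perp,
\end{equation}
and $W_\alpha=m_\alpha^\perp$ for all other arcs. The map
\begin{equation}\label{coords}
M_\C\to M_\C/\C u_1\oplus\C,\qquad s\mapsto(s\bmod u_1,\ \inn s{n_v})
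\end{equation}
is an isomorphism. By part b) of Lemma \ref{cohomology}, the map \eqref{onto} is therefore surjective for this choice.

The next proposition says that these conditions determine a realization. It is proved in the Appendix.

\begin{prop}\label{rigid}
Let $C$ be a realization of $\Xi$, and let $Y$ be a realization of $\Xi$ or of $\Xi^+$ which has the same phase as $C$ on every arc of $\Xi$. For each such arc let $z_\alpha$ be a point of $C$ over $x_\alpha$. Suppose that $Y$ contains a point $z_\alpha e^{\beta_\alpha}$ with $\beta_\alpha\in W_\alpha\otimes\Lambda_+$, for each of these arcs. Then $C\subset Y$.
\end{prop}

\subsection{Proof of Theorem \ref{main_thm}}
Part a) was proved in Proposition \ref{curve}. Let $C$ be a realization of $\Xi$.

\medskip
{\it Step 1: the local system.}
Take any complex local system $\rho_0$ on $\cL$. By Corollary \ref{comb_unobstructed} and Propositions \ref{edge} and \ref{curve}, there is a realization $Y_0$ of $\Xi^+$ which has the phase of $\rho_0$ along the edges of $\Xi$. By Lemma \ref{initial}, for each vertex $v$ there is a $\tau_v\in\Hom(N,\C^*)$ such that
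\[
\ini_v(C)=\tau_v\cdot\ini_v(Y_0).
\]
Along an edge at $v$ with direction $u$, the restriction of $\tau_v$ to $u^\perp$ is the ratio of the phases of $C$ and $Y_0$. Both phases are constant along the edge. So if the edge joins $v$ and $v'$, then $\tau_v$ and $\tau_{v'}$ agree on $u^\perp$.

Regard $\tau_v$ as a local system on $T$ and pull it back to $\cL_v$. These local systems are isomorphic on the tori over the edges, so they can be glued to a local system $\tau$ on $\cL$. The phase of $\rho=\rho_0\otimes\tau$ is the phase of $C$ along every edge. We build the comb using $\rho$.

\medskip
{\it Step 2: a comb through $C$.}
For each arc of $\Xi$ let $z_\alpha$ be a point of $C$ over $x_\alpha$. For the halves of the teeth let $z_\alpha$ be any point with the right phase. Apply Proposition \ref{hensel} with the spaces \eqref{spaces}. We obtain a solution $(b,\psi_\alpha,\beta_\alpha)$ of \eqref{mc} and \eqref{incidence}. By Proposition \ref{curve}, the support of $p+b$ contains a realization $Y$ of $\Xi^+$ which passes through all the points $z_\alpha e^{\beta_\alpha}$. By Proposition \ref{rigid} we have $C\subset Y$.

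Since all multiplicities are one, the rest of $Y$ is a union of realizations of the lines $\ell_i$. Denote by $+$ and $-$ the two halves of $\ell_i$. All points of a realization of a line have the same position, so
\begin{equation}\label{straight}
z_+e^{\beta_+}\ \text{and}\ z_-e^{\beta_-}\ \text{have the same restriction to}\ w_i^\perp .
\end{equation}

\medskip
{\it Step 3: the bounding cochain is triangular.}
Let $y$ be the component of $b$ in $Q$. We claim that $y=0$. Otherwise let $E=\val y$, and choose $i$ such that the coefficient $\bar y$ of $t^E$ in the $Q_i$ component is not zero.

Every term in the $Q_i$ component of \eqref{mc} has an input in $Q_i$. At order $t^E$ this equation reads $d\bar y=0$. So $\bar y$ is a non-zero constant on $K_i$.

Now consider the $CF(Z_i)$ component of \eqref{mc}, and the equations \eqref{incidence} for the two halves of $\ell_i$. A composable string which starts and ends on $Z_i$ either stays on $Z_i$ or has an entry in $Q_i$. So the terms which do not involve $y$ involve only the component $b_i\in CF(Z_i)$ of $b$. They are exactly the terms of the corresponding system for the cylinder $Z_i$ alone. The terms which do involve $y$ are
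\[
\pm t^E\gamma_i(\bar y)+o(t^E)\ \text{ in \eqref{mc}},\qquad o(t^E)\ \text{ in \eqref{incidence}}.
\]
Hence $(b_i,\psi_\pm,\beta_\pm)$ solves the system for $Z_i$ modulo $t^E$. By Proposition \ref{hensel} it is congruent modulo $t^E$ to an exact solution $(b_i',\psi'_\pm,\beta'_\pm)$ of that system.

Let $a$ and $\bar\beta_\pm$ be the coefficients of $t^E$ in $b_i-b_i'$ and in $\beta_\pm-\beta_\pm'$. Subtracting the two systems and using \eqref{linear}, we find
\[
da=\pm\gamma_i(\bar y),\qquad \bar\beta_+=\epsilon\,[a|_{T_+}],\qquad\bar\beta_-=\epsilon\,[a|_{T_-}],
\]
with the same sign $\epsilon$ at both ends. By the jump formula, $\bar\beta_+\neq\bar\beta_-$ in $M_\C/\C w_i$.

On the other hand, by Proposition \ref{curve} the points $z_\pm e^{\beta'_\pm}$ lie on a realization of $\ell_i$, namely the support of $b_i'$. So they also have the same restriction to $w_i^\perp$. Comparing with \eqref{straight} we get $\beta_+-\beta_+'=\beta_--\beta_-'$ modulo $w_i$. Hence $\bar\beta_+=\bar\beta_-$. This contradiction proves the claim.

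\medskip
{\it Step 4: removing the teeth.}
Since $y=0$, a string of inputs from $p+b$ which starts on $\cL$ can never leave it. So the $CF(\cL)$ component of \eqref{mc} says that the component $b_\cL$ of $b$ satisfies
\[
\sum_k\m_k(b_\cL,\dots,b_\cL)=0 .
\]
Thus $(\rho,b_\cL)$ is a brane on $\cL$. For the same reason, the equations \eqref{incidence} for the arcs of $\Xi$ say that the points $z_\alpha e^{\beta_\alpha}$ lie in the support of this brane. By Proposition \ref{curve} they lie on the realization of $\Xi$ contained in that support. By Proposition \ref{rigid} this realization contains $C$, and since it is irreducible it equals $C$. This completes the proof of Theorem \ref{main_thm}. \qed

\section{Examples and some questions}\label{examples_sec}

\subsection{Curves of genus one}
Let $\Xi$ be a smooth tropical curve with exactly one cycle. Suppose that an affine hyperplane $H$ contains the cycle but not all of $\Xi$. Consider the connected component of $\Xi\cap H$ which contains the cycle, and its vertices at which $\Xi$ leaves $H$. The curve is \emph{well spaced} if, for every such $H$, the minimal lattice distance from the cycle to one of these vertices is attained at least twice. For trivalent curves in characteristic zero, this condition is equivalent to realizability \cite[Theorem 3.4]{speyer}, \cite{rsw}. We obtain the following statement, which was anticipated in \cite{hicks_real}.

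\begin{cor}
A Lagrangian lift of a smooth tropical curve of genus one, with rational vertices, is unobstructed if and only if the curve is well spaced.
\end{cor}

\begin{ex}
Take a smooth plane tropical curve whose Newton polygon has vertices $(0,0)$, $(1,2)$ and $(2,1)$. It is a triangle with three rays, whose directions we call $v_1,v_2,v_3$. Place it in $\R^2\times0\subset\R^3$. On the $k$-th ray, at lattice distance $d_k>0$ from the triangle, split the ray into two rays with directions $v_k+e_3$ and $-e_3$. We get a smooth tropical curve in $\R^3$, and the diffeomorphism type of its lift does not depend on the $d_k$. For rational data, the lift is unobstructed exactly when the minimum of $d_1,d_2,d_3$ is attained at least twice. In the other cases no choice of rank one local system removes the obstruction.
\end{ex}

In higher genus, every realizability theorem for smooth tropical curves now gives unobstructed Lagrangians. This applies for instance to the curves with rational vertices which are not superabundant \cite{cfpu}.

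\subsection{Different branes with the same support}
By Theorem \ref{main_thm}, the set of curves which occur as supports depends only on $\Xi$. It does not depend on the spin structure of $\cL$, or on the twists of \cite[\S5.1]{matessi}.

Let $g$ be the genus of $\Xi$. In Step 1 the gluing of $\tau$ was arbitrary, and the choices form a torsor over $H^1(\Xi,\C^*)\cong(\C^*)^g$. So every realization is the support, up to a finite set, of branes with a $g$ dimensional family of local systems. Two of these branes with different local systems have no morphisms of degree zero, since already modulo $\Lambda_+$ there are none. This agrees with the mirror picture: a realization is a Mumford curve of genus $g$, and $(\C^*)^g$ is the Jacobian of its reduction.

\subsection{Beyond smooth curves}
Our proof does not cover vertices of higher valency or multiplicity. Near such a vertex a realization has moduli other than translations, and these would have to be matched with the first cohomology of $\cL_v$. It also leaves open the case of tropical varieties of higher dimension and codimension. There one would need teeth which cancel the obstructions coming from strata of every dimension.

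\section{Appendix}

Here we prove Proposition \ref{rigid}. The argument is a non-archimedean maximum principle. It is related to the computation of the normal sheaf of a degenerate curve in \cite{nishinou_siebert}.

\subsection{The distance between the two curves}
Let $e$ be an edge of $\Xi$ with direction $u$, and let $\zeta=z^{m_\alpha}$ be the coordinate on the corresponding annulus. Over each arc of $e$, both $C$ and $Y$ are graphs over a subannulus. Choose a basis of $u^\perp$, dual to $w_1,\dots,w_{n-1}$ if $e$ is bounded, and call the corresponding characters $z_1,\dots,z_{n-1}$. Define
\[
R_j(\zeta)=\frac{z_j|_Y}{z_j|_C}-1,\qquad \lambda(x)=\min_j\val_x(R_j),
\]
where $\val_x$ is the Gauss valuation over $x\in e$. Since the phases agree, $\lambda>0$ on each arc. If $\lambda$ is infinite on some arc, then $C\subset Y$ because $C$ is irreducible. We assume from now on that $\lambda$ is finite, and we derive a contradiction.

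\begin{lem}\label{poles}
On a bounded edge $e$, the function $R_j$ extends to a meromorphic function on the whole annulus over the interior of $e$. It has at most one pole, which is simple and lies over the crossing $c_j$.
\end{lem}

\begin{proof}
If $Y$ realizes $\Xi$ there are no poles. Otherwise consider the part of $Y$ lying over the interior of $e$ and its teeth. Add to it the two points at infinity of each tooth. At these points of the $j$-th tooth, $z_j$ has one simple zero and one simple pole, while $\zeta$ and the other $z_k$ are units. The map $\zeta$ from this curve to the annulus is proper, and it has degree one. So exactly one component dominates the annulus, and it does so isomorphically. On this component $z_j$ has at most one pole, as required.
\end{proof}

Thus $\lambda$ is continuous and piecewise linear on the interior of each edge. On a ray it is non-decreasing towards infinity, since the $R_j$ extend across the puncture.

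\begin{lem}\label{vertex}
The function $\lambda$ extends continuously to each vertex $v$, and $\lambda(v)>0$. Suppose that it has a local minimum at $v$, with value $E$. Then there is a non-zero $s_v\in M_\C$ such that
\[
(R_j)_j=t^E(s_v\bmod u)+o(t^E)
\]
at all interior points near $v$ of each edge at $v$, where $u$ is the direction of the edge.
\end{lem}

\begin{proof}
By Lemma \ref{initial}, after a translation and in the coordinates of that lemma, we can assume that $v=0$ and that $\ini_v(C)=\ini_v(Y)$ is the line \eqref{line}. Choose Laurent polynomials $g_2,\dots,g_n$ in the ideal of $Y$ whose initial forms at $v$ are
\[
\bar g_2=1+z_1+z_2,\qquad \bar g_k=z_k-1\quad(k\ge3).
\]
Let $x$ be a point near $v$ in the interior of an edge. The initial forms of the $g_k$ at $x$ are binomials which cut out $\ini_x(Y)=\ini_x(C)$ transversally. Therefore, after normalizing the $g_k$ by their tropical values $\trop(g_k)(x)$, their restrictions to $C$ are obtained from the $R_j$ by a matrix which is invertible over the power bounded functions. This gives
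\begin{equation}\label{distance}
\lambda(x)=\min_k\big(\val_x(g_k|_C)-\trop(g_k)(x)\big).
\end{equation}
The right hand side is continuous at $v$. Its value there is positive, since the $\bar g_k$ vanish on $\ini_v(C)$.

Let $h_k$ be the reduction of $t^{-E}g_k|_C$ at $v$, where $E=\lambda(v)$. The $h_k$ are regular functions on the line \eqref{line} in the torus, and they are not all zero. If $h_k\ne0$, the slope of $\val_x(g_k|_C)$ along an edge at $v$ is the order of vanishing of $h_k$ at the corresponding puncture. The slope of $\trop(g_k)$ is $-1$ when $k=2$ and the edge has direction $u_0$, and it is zero in all other cases.

If $v$ is a local minimum, \eqref{distance} shows that $h_k$ has no poles for $k\ge3$, and that $h_2$ has at most a simple pole, at the puncture where $z_1=z_2=\infty$. So $h_k$ is constant for $k\ge3$, and $h_2$ is a linear combination of $z_1$ and $z_2$.

Translating $C$ by $e^{t^Es}$, with $s=(s_1,\dots,s_n)$, adds $s_1z_1+s_2z_2$ to $h_2$ and $s_k$ to $h_k$. So there is an $s_v\ne0$ such that for the translated curve we have $\lambda(v)>E$, and hence $\lambda>E$ near $v$. At an interior point of an edge, the non-constant terms in the Laurent series describing $C$ have positive relative valuation. So this translation multiplies the position of $C$, at a fixed value of $\zeta$, by $e^{t^Es_v}(1+o(t^E))$. The formula follows.
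\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
The continuous function $\lambda$ attains a minimum $E$ on $\Xi$. Consider the Laurent series of $R_j$ on an arc $\alpha$. Each of its terms has valuation at least $E$ along the whole arc. The valuation of a non-constant term is a non-constant affine function, so it is greater than $E$ at interior points. Hence on the open arc
\begin{equation}\label{leading}
(R_j)_j=t^Es_\alpha+o(t^E)
\end{equation}
for a constant $s_\alpha\in M_\C/\C u_\alpha$.

If $\lambda(v)=E$, let $s_v\ne0$ be given by Lemma \ref{vertex}. If $\lambda(v)>E$, put $s_v=0$. In both cases $s_\alpha=s_v\bmod u_\alpha$ for the three arcs at $v$. Evaluate \eqref{leading} at the marked points of $\alpha_1(v)$ and $\alpha_2(v)$. The hypothesis $\beta_\alpha\in W_\alpha\otimes\Lambda_+$ gives $s_v\in\C u_1$ and $\inn{s_v}{n_v}=0$. Since \eqref{coords} is an isomorphism, $s_v=0$. So $\lambda>E$ at every vertex, and $s_\alpha=0$ for every arc adjacent to a vertex.

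On a bounded edge, Lemma \ref{poles} shows that the $j$-th component of $s_\alpha$ can change only at the crossing $c_j$. It vanishes on the first and on the last arc, hence on all of them. Thus $\lambda>E$ on every open arc.

The minimum must therefore be attained at a crossing. There, for some $j$, the reduction of $t^{-E}R_j$ is a non-zero rational function on $\PP^1$. It vanishes at $0$ and at $\infty$, because $\lambda>E$ on the two adjacent arcs. By Lemma \ref{poles} it has at most one pole, counted with multiplicity. This is impossible, and the proposition is proved. \qed

\end{document}
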